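\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Nq}{\mathfrak{N}^{\ell^2}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Maximal regularity fails for positive and for contraction semigroups]{Maximal regularity on $L^p$ fails for positive semigroups and for contraction semigroups when $p$ is not $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Weis, a bounded analytic semigroup on $L^p$ has maximal regularity if it is both positive and contractive for positive times. We show that neither hypothesis suffices alone. For each $p\in(1,\infty)\setminus\{2\}$ we construct two bounded analytic semigroups on $L^p$ without maximal regularity: one is positive with norm at most $1+\varepsilon$, and the other is contractive.

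In the opposite direction, we prove that the negative generator of \emph{every} contraction semigroup on $L^p$ is $R$-sectorial of angle at most $\pi/2$. Hence contractivity on a sector, however thin, implies maximal regularity, with no positivity assumption.

An appendix uses the first construction to show that the pointwise ergodic theorem fails for positive power bounded operators on $L^p$, for every $1<p<\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Br\'ezis asked whether every generator of a bounded analytic semigroup on $L^p$, $1<p<\infty$, has maximal regularity. This is true for $p=2$ \cite{dS}, and Kalton and Lancien \cite{KaLa} proved it false for every other $p$; see \cite{Fa1} for explicit examples. Lamberton \cite{La} obtained maximal regularity for analytic semigroups that are contractive on every $L^q$, and Weis \cite{We2} for those that are positive and contractive on the single space $L^p$. This leaves two natural conjectures for a bounded analytic semigroup $T(t)=e^{-tA}$ on $L^p$:
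\begin{align}
T(t)\geq 0 \text{ for all } t>0 \quad&\Longrightarrow\quad A \text{ has maximal regularity}, \label{eq:P}\\
\|T(t)\|\leq 1 \text{ for all } t>0 \quad&\Longrightarrow\quad A \text{ has maximal regularity}. \label{eq:C}
\end{align}
Here \emph{maximal regularity} means that for one, equivalently every, $1<r<\infty$,
\[
\|Au\|_{L^r(0,\infty;L^p)}\leq C\|f\|_{L^r(0,\infty;L^p)},\qquad u(t)\equiv\int_0^tT(t-s)f(s)\,ds .
\]
See the survey \cite{Fa2} for these problems. The closest earlier result known to us is due to Fackler \cite{Fa3}, who refuted the analogue of \eqref{eq:P} on the lattices $\ell^p(\ell^q)$ with $p\neq q$.

Both conjectures compare a scalar condition with a quadratic one. The scalar characteristic of a family $\mathcal{T}$ of operators on $L^p$ is $\mathfrak{N}_p(\mathcal{T})\equiv\sup_{B\in\mathcal{T}}\|B\|$. Its \emph{quadratic} characteristic $\Nq_p(\mathcal{T})$ is the best constant in
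\begin{equation}\label{eq:quad}
\Big\|\Big(\sum_k|B_kf_k|^2\Big)^{\frac12}\Big\|_{p}\leq C\Big\|\Big(\sum_k|f_k|^2\Big)^{\frac12}\Big\|_{p},
\end{equation}
over all finite sequences $B_k\in\mathcal{T}$ and $f_k\in L^p$. Finiteness of $\Nq_p(\mathcal{T})$ is the same as $R$-boundedness of $\mathcal{T}$. Put $\Sigma_\theta\equiv\{z\neq0:|\arg z|<\theta\}$. The angles of sectoriality and of $R$-sectoriality, $\omega(A)$ and $\omega_R(A)$, are the infima of those $\omega\in(0,\pi)$ for which the family
\[
\{\lambda(\lambda+A)^{-1}:\lambda\in\Sigma_{\pi-\omega}\}
\]
exists and has finite scalar, respectively quadratic, characteristic. Bounded analyticity means $\omega(A)<\pi/2$, while maximal regularity means $\omega_R(A)<\pi/2$; see Section \ref{sub:weis}. Our first theorem shows that contractivity alone yields a quadratic estimate.

\begin{theorem}\label{thm:sector}
Let $1<p<\infty$, and let $-A$ generate a $C_0$-semigroup $T$ on $L^p(\mu)$.
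\begin{enumerate}
\item If $\|T(t)\|\leq1$ for all $t>0$, then $\omega_R(A)\leq\pi/2$.
\item If $T$ is analytic and $\|T(z)\|\leq1$ on $\Sigma_\theta$ for some $0<\theta\leq\pi/2$, then $\omega_R(A)\leq\pi/2-\theta$. In particular $A$ has maximal regularity.
\end{enumerate}
\end{theorem}

Part (2) assumes contractivity for complex times. When contractivity is known only for real times, the standard result needs positivity as well.

\begin{theorem}[Weis \cite{We2}]\label{thm:weis}
Let $1<p<\infty$, and let $-A$ generate a bounded analytic semigroup on $L^p(\mu)$ with $T(t)\geq0$ and $\|T(t)\|\leq1$ for all $t>0$. Then $A$ has maximal regularity.
\end{theorem}

Our two main theorems show that neither hypothesis can be removed, so that \eqref{eq:P} and \eqref{eq:C} are both false. We say that a semigroup has \emph{full angle} if it is bounded and analytic on $\Sigma_\theta$ for every $\theta<\pi/2$, that is, if $\omega(A)=0$.

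\begin{theorem}\label{thm:positive}
Let $p\in(1,\infty)\setminus\{2\}$ and $\varepsilon>0$. There is a semigroup $T(z)=e^{-zA}$ of full angle on a space $L^p(\mu)$ such that
\[
T(t)\geq0\quad(t>0),\qquad \|T(z)\|\leq(1+\varepsilon)\frac{|z|}{\Re z}\quad(\Re z>0),
\]
and yet $\Nq_p(\{T(t):t>0\})=\infty$. In particular $A$ does not have maximal regularity.
\end{theorem}

\begin{theorem}\label{thm:contractive}
Let $p\in(1,\infty)\setminus\{2\}$. There is a semigroup $T(z)=e^{-zA}$ of full angle on a space $L^p(\mu)$ such that $\|T(t)\|\leq1$ for all $t>0$, and yet $\omega_R(A)=\pi/2$. In particular $A$ does not have maximal regularity.
\end{theorem}

\begin{remark}
These examples also show that Theorem \ref{thm:sector} is sharp when $p\neq2$. The angle $\pi/2$ in part (1) cannot be lowered, even if $\omega(A)=0$. The bound $1$ in part (2) cannot be replaced by any larger constant, even for positive semigroups.
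\end{remark}

The idea behind both constructions comes from two weight theory. Alexis, Luna-Garcia, Sawyer and Uriarte-Tuero \cite{ALSU} disproved the scalar $T1$ theorem for doubling measures when $p\neq2$. They start from a pair of weights from \cite{SaWi} whose averaging operators are uniformly bounded but violate \eqref{eq:quad}. Thus the scalar Muckenhoupt condition holds and the quadratic one of Hyt\"onen and Vuorinen fails; see \cite{Vu}. They then remodel the weights, following \cite{NaVo,KaTr}, by inserting independent copies at widely separated scales. This gives the weights the required regularity, keeps the scalar quantities bounded, and preserves the quadratic obstruction. We apply the same scheme with time scales in place of spatial frequencies. The proofs are arranged as follows.
\begin{itemize}
\item In Section \ref{sec:sector} we prove Theorem \ref{thm:sector} by telescoping the resolvent into contractions.
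\item In Section \ref{sec:pair} we give a pair of measures that satisfies a scalar Muckenhoupt condition with a tail, but fails the quadratic condition for $p<2$.
\item In Section \ref{sec:remodel} we chain together independent copies of such pairs. This produces nested \emph{positive} projections of norm close to $1$ with infinite quadratic characteristic.
\item In Section \ref{sec:positive} we assign a separate time scale to each projection and obtain Theorem \ref{thm:positive}. Passing from projections to semigroups in this way is the Schauder multiplier method of \cite{BaCl,KaLa,Fa1}.
\item In Section \ref{sec:contractive} we build a contraction that has a spectral gap on $L^p$ but none on $L^2$, and run independent copies of it at separated rates. The scalar characteristic of the result is governed by the $L^p$ norm and the quadratic one dominates the $L^2$ norm, which gives Theorem \ref{thm:contractive}.
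\end{itemize}

Appendix \ref{app} records another consequence of Section \ref{sec:remodel}: Akcoglu's ergodic theorem for positive contractions on $L^p$ does not extend to positive operators whose powers have norm at most $1+\varepsilon$.

\section{Preliminaries}

\subsection{Conventions}
All measure spaces are $\sigma$-finite, and $L^p$ is complex unless stated otherwise. The conjugate exponent of $p$ is $p'$. Adjoints are taken for the bilinear pairing $\langle f,g\rangle=\int fg$. A Markov kernel $P$ acts on bounded measurable functions, with $P\geq 0$ and $P1=1$.

\subsection{Vector-valued extensions and duality}
We use three standard facts.

\begin{lemma}\label{lem:facts}
Let $1<p<\infty$.
\begin{enumerate}
\item (Marcinkiewicz--Zygmund) A bounded operator $B$ on $L^p$, applied coordinatewise, has the same norm on $L^p(\ell^2)$.
\item $\Nq_p(\mathcal{T})=\Nq_{p'}(\{B^*:B\in\mathcal{T}\})$.
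\item $\Nq_p$ is subadditive under unions and sums of families. It does not increase when the members of a family are multiplied by scalars of modulus at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply $B$ to $\sum\gamma_kf_k$ with independent standard complex Gaussians $\gamma_k$, and use $\mathbb{E}|\sum\gamma_ka_k|^p=c_p(\sum|a_k|^2)^{p/2}$. Part (2) is the duality of $L^p(\ell^2)$ and $L^{p'}(\ell^2)$, and (3) is immediate from \eqref{eq:quad}.
\end{proof}

The adjoint of a $C_0$-semigroup on $L^p$ is a $C_0$-semigroup on $L^{p'}$ with the same norms, and analyticity and positivity are preserved. By part (2), each of our theorems therefore needs to be proved on only one side of $p=2$.

\subsection{Maximal regularity as a quadratic condition}\label{sub:weis}

\begin{theorem}[{\cite[Theorem 4.2]{We1}}; see also \cite{KuWe}]\label{thm:char}
Let $1<p<\infty$, and let $-A$ generate a bounded analytic semigroup $T$ on $L^p(\mu)$. The following are equivalent:
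\begin{enumerate}
\item $A$ has maximal regularity;
\item $\omega_R(A)<\pi/2$;
\item $\Nq_p(\{T(z):z\in\Sigma_\theta\})<\infty$ for some $\theta>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The generators constructed below are bounded, so the failure occurs on the half-line. For failure on bounded intervals, replace $A$ by $\bigoplus_{j\geq1}jA$ on $\ell^p(L^p)$, which retains positivity and all norm bounds. If this operator had maximal regularity on $(0,\tau)$, then by scaling $A$ would have it on every $(0,j\tau)$ with one constant, and hence on $(0,\infty)$.
\end{remark}

\section{Proof of Theorem \ref{thm:sector}}\label{sec:sector}

By duality we may assume $p\geq2$. Suppose that $-A$ generates a contraction semigroup, so that $R_t\equiv(I+tA)^{-1}$ is a contraction for every $t>0$. The next proof is modelled on the convexity argument for the dual form of Doob's inequality \cite{BDG}, which underlies Stein's inequality for conditional expectations. It uses no positivity.

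\begin{lemma}\label{lem:powers}
For every $n\geq1$ we have $\Nq_p(\{R_{2^k}^{\,n}:k\in\mathbb{Z}\})\leq C_p\,n$.
\end{lemma}

\begin{proof}
Let $t_0$ be a power of $2$ and $t_k\equiv2^kt_0$. After grouping repeated operators in \eqref{eq:quad}, it suffices to take $f_0,\dots,f_m\in L^p(\ell^2)$, set $F\equiv(\sum_k|f_k|^2)^{1/2}$, and prove
\begin{equation}\label{eq:goal}
\Big\|\Big(\sum_{k=0}^m|R_{t_k}^nf_k|^2\Big)^{\frac12}\Big\|_p\leq C_p\,n\|F\|_p .
\end{equation}
Here $|\cdot|$ is the $\ell^2$ norm, and we may assume $\|F\|_p=1$. Define the commuting contractions
\[
B_0\equiv R_{t_0},\qquad B_j\equiv(I+t_{j-1}A)R_{t_j}=\tfrac12(I+R_{t_j})\quad(j\geq1).
\]
Their products telescope:
\[
B_0\cdots B_k=R_{t_k},\qquad B_j\cdots B_k=R_{t_k}+2^{j-1-k}(I-R_{t_k})\quad(1\leq j\leq k).
\]
Set $X_{j,k}\equiv(B_j\cdots B_k)^n$. Since $\|X^n-Y^n\|\leq n\|X-Y\|$ for contractions,
\begin{equation}\label{eq:close}
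\|X_{j,k}-X_{0,k}\|\leq n\,2^{j-k}\qquad(0\leq j\leq k).
\end{equation}
Put
\[
v_j\equiv\Big(\sum_{k=j}^m|X_{j,k}f_k|^2\Big)^{\frac12},\qquad v_{m+1}\equiv0,\qquad v_*\equiv\max_jv_j .
\]
The left side of \eqref{eq:goal} is $x\equiv\|v_0\|_p$.

The vector $(X_{j,k}f_k)_{k\geq j}$ is the image of $\big(f_j,(X_{j+1,k}f_k)_{k>j}\big)$ under the single contraction $B_j^n$. Lemma \ref{lem:facts}(1) and the convexity of $s\mapsto s^{p/2}$ give
\[
\int v_j^p\leq\int\big(|f_j|^2+v_{j+1}^2\big)^{\frac p2}\leq\int v_{j+1}^p+\frac p2\int|f_j|^2(F+v_*)^{p-2}.
\]
Summing in $j$ and using H\"older's inequality,
\begin{equation}\label{eq:boot}
x^p\leq\frac p2\int F^2(F+v_*)^{p-2}\leq\frac p2\big(1+\|v_*\|_p\big)^{p-2}.
\end{equation}

It remains to compare $v_*$ with $v_0$. Pointwise $v_j\leq v_0+e_j$, where $e_j\equiv\sum_{k\geq j}|(X_{j,k}-X_{0,k})f_k|$. By \eqref{eq:close} and Lemma \ref{lem:facts}(1), $\|e_j\|_p\leq n\sum_{k\geq j}2^{j-k}\|f_k\|_p$. Young's inequality and $p\geq2$ then give
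\[
\big\|\max_je_j\big\|_p\leq\Big(\sum_j\|e_j\|_p^p\Big)^{\frac1p}\leq2n\Big(\sum_k\|f_k\|_p^p\Big)^{\frac1p}\leq2n .
\]
So \eqref{eq:boot} yields $x^p\leq\frac p2(1+2n+x)^{p-2}$. Either $x\leq1+2n$, or else $x^2\leq2^{p-3}p$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sector}]
(1) Fix $0<\psi<\pi/2$. Given $\lambda\in\Sigma_\psi$, choose a power $\beta$ of $2$ such that $r\equiv|\lambda|/\beta$ satisfies $\frac12\cos\psi<r\leq\cos\psi$. Then
\[
|1-\lambda/\beta|^2\leq1-2r\cos\psi+r^2\leq1-\tfrac12\cos^2\psi\equiv\rho^2<1 .
\]
The Neumann series at $\beta$ reads
\[
\lambda(\lambda+A)^{-1}=\sum_{n\geq0}\frac\lambda\beta\Big(1-\frac\lambda\beta\Big)^nR_{1/\beta}^{\,n+1}.
\]
By Lemmas \ref{lem:facts}(3) and \ref{lem:powers}, the family $\{\lambda(\lambda+A)^{-1}:\lambda\in\Sigma_\psi\}$ has quadratic characteristic at most $C_p\sum_n(n+1)\rho^n<\infty$.

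(2) Let $0<\varphi<\theta$ and $\varphi<\psi<\pi/2$. Both $-e^{i\varphi}A$ and $-e^{-i\varphi}A$ generate contraction semigroups. Applying (1) to them shows that $\lambda(\lambda+A)^{-1}$ has finite quadratic characteristic on
\[
e^{-i\varphi}\Sigma_\psi\cup e^{i\varphi}\Sigma_\psi=\Sigma_{\psi+\varphi}.
\]
Letting $\varphi\to\theta$ and $\psi\to\pi/2$ gives $\omega_R(A)\leq\pi/2-\theta$, and Theorem \ref{thm:char} applies.
\end{proof}

\section{A pair of measures which satisfies a scalar Muckenhoupt condition but fails the quadratic one}\label{sec:pair}

For $K\geq1$, let $\mathcal{D}_K$ be the set of dyadic intervals $I\subseteq[0,1)$ with $|I|\geq2^{1-K}$. It consists of $K$ generations. Write $c(I)$ for the center of $I$, $I_+$ for its right half, and $E_Jg$ for the average of $g$ over $J$. Our two measures are Lebesgue measure on $[0,1)$ and the measure $\nu_K(\{I\})\equiv|I|$ on $\mathcal{D}_K$, which has total mass $K$. The averaging operators between them are $g\mapsto(E_{I_+}g)\one_{\{I\}}$.

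\begin{proposition}\label{prop:pair}
Let $1<q<\infty$.
\begin{enumerate}
\item For every $s\in[0,1)$ and $g\in L^q[0,1)$,
\[
\sum_{I\in\mathcal{D}_K:\ c(I)\leq s}|I|\,\big|E_{I_+}(g\one_{[s,1)})\big|^q\leq(4q')^q\|g\|_q^q .
\]
\item The functions $g_I\equiv\one_{I_+}$, $I\in\mathcal{D}_K$, satisfy
\[
\Big\|\Big(\sum_I|E_{I_+}g_I|^2\one_{\{I\}}\Big)^{\frac12}\Big\|_{L^q(\nu_K)}=K^{\frac1q},\qquad\Big\|\Big(\sum_I|g_I|^2\Big)^{\frac12}\Big\|_{q}\leq K^{\frac12}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Extend $g$ by zero and put $G(r)\equiv\int_s^{s+r}|g|$. A term of the sum vanishes unless $s\in I_+$, so there is at most one nonzero term for each dyadic length $\ell=|I_+|$. That term is at most
\[
2\ell\Big(\frac{G(\ell)}\ell\Big)^q\leq2^{q+1}\int_\ell^{2\ell}\Big(\frac{G(r)}r\Big)^qdr .
\]
Sum in $\ell$ and apply Hardy's inequality $\|G(r)/r\|_{L^q(0,\infty)}\leq q'\|g\|_q$.

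(2) The first square function is identically $1$, and each point lies in at most $K$ of the intervals $I_+$.
\end{proof}

Thus the scalar condition holds uniformly in $K$, even when all averages that straddle a point $s$ are added together. For $q<2$ the quadratic characteristic is at least $K^{1/q-1/2}$.

\section{A remodeling argument to obtain nested positive projections}\label{sec:remodel}

\begin{proposition}\label{prop:proj}
Let $0<\delta<1$. There are a space $(X,\mu)$ of infinite measure, a set $Y\subset X$ with $\mu(Y)=1$, and Markov kernels $P_0=I,P_1,P_2,\dots$ on $X$ with the following properties.
\begin{enumerate}
\item $P_iP_j=P_{\max(i,j)}$ for all $i,j$.
\item For every $1<q<\infty$ and every $i$,
\[
\|P_i\|_{L^q(\mu)\to L^q(\mu)}\leq M_q(\delta)\equiv(1+\delta)^{\frac1q}\big(1+(4q'+1)\delta^{\frac1q}\big).
\]
\item $\Nq_q(\{P_i:i\geq2\})=\infty$ for every $1<q<2$.
\item For every $x\in X$, the sequence $P_i\one_Y(x)$ takes each of the values $0$ and $1$ infinitely often.
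\end{enumerate}
\end{proposition}

\subsection{The construction}
Put $b_m\equiv2^{-m}$ and $a_m\equiv\delta K_mb_m$ for $m\geq1$. The integers $K_1<K_2<\cdots$ are chosen inductively, so large that
\begin{equation}\label{eq:growth}
\sum_{k<m}(a_k+b_k)\leq\delta a_m .
\end{equation}
Give $\mathcal{D}_{K_m}$ the probability measure $\nu_{K_m}/K_m$, and let $\rho_m$ be the product probability on
\[
Z_m\equiv\prod_{k\geq m}\mathcal{D}_{K_k}=\mathcal{D}_{K_m}\times Z_{m+1}.
\]
Let $Y_m\equiv[0,1)\times Z_{m+1}$. We take $X$ to be the disjoint union of all the sets $Z_m$ and $Y_m$, with
\[
\mu\equiv a_m\rho_m\ \text{ on } Z_m,\qquad\mu\equiv b_m\,dy\times\rho_{m+1}\ \text{ on } Y_m .
\]
Set $Y\equiv\bigcup_mY_m$. Then $\mu(Y)=1$, and $\mu(X)=\infty$ by \eqref{eq:growth}.

We call $Z_m\cup Y_m$ the $m$th \emph{stage}. For each $z\in Z_{m+1}$ it contains a copy of the pair of Section \ref{sec:pair}. A point $x$ of an earlier stage carries an independent coordinate for stage $m$ and for each later stage. These coordinates form its \emph{tail} $x^{(m)}\in Z_m$, which has distribution $\rho_m$ when $x$ is chosen at random from the earlier stages.

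Consider the Markov chain on $X$ with transitions
\[
(I,z)\in Z_m\ \longrightarrow\ (y,z)\in Y_m\ \longrightarrow\ z\in Z_{m+1},
\]
where $y$ is uniformly distributed in $I_+$. For $m\geq1$ and $s\in2^{-K_m}\mathbb{Z}\cap[0,1)$, let
\[
V_{m,s}\equiv\{(I,z)\in Z_m:c(I)>s\}\cup\{(y,z)\in Y_m:y\geq s\}\cup\bigcup_{k>m}(Z_k\cup Y_k).
\]
Define $P_{m,s}f(x)$ as the expected value of $f$ at the first point of $V_{m,s}$ visited by the chain started at $x$. Explicitly, $P_{m,s}f=f$ on $V_{m,s}$, and
\begin{align}
P_{m,s}f(y,z)&=f(z) &&\text{on } Y_m,\ y<s,\label{eq:p1}\\
P_{m,s}f(I,z)&=E_{I_+}\big(f(\cdot,z)\one_{[s,1)}\big)+\frac{|I_+\cap[0,s)|}{|I_+|}f(z) &&\text{on } Z_m,\ c(I)\leq s,\label{eq:p2}\\
P_{m,s}f(x)&=P_{m,s}f(x^{(m)}) &&\text{on the earlier stages.}\label{eq:p3}
\end{align}
List the pairs $(m,s)$ in lexicographic order, and call the resulting operators $P_0,P_1,\dots$. Since $V_{1,0}=X$, we have $P_0=I$.

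\subsection{The scalar conditions}
We first prove (1). The sets $V_{m,s}$ decrease along the list. If $i\leq j$, the chain reaches the $i$th set no later than the $j$th, so $P_iP_j=P_j$ by the strong Markov property. Also $P_if=f$ on the $j$th set, so $P_jP_i=P_j$.

To prove (2), write $P=P_{m,s}$ and take $f\geq0$. By Proposition \ref{prop:pair}(1), applied for each $z$, the first term of \eqref{eq:p2} has $q$th power integral at most
\[
\frac{a_m}{K_m}(4q')^q\int_{Z_{m+1}}\int_0^1f(y,z)^q\,dy\,d\rho_{m+1}(z)=\delta(4q')^q\int_{Y_m}f^q\,d\mu .
\]
The second term of \eqref{eq:p2} and the right side of \eqref{eq:p1} are at most $f(z)$. By \eqref{eq:growth}, their $q$th power integral over stage $m$ is at most
\[
(a_m+b_m)\int_{Z_{m+1}}f^q\,d\rho_{m+1}\leq\delta\int_{Z_{m+1}}f^q\,d\mu .
\]
Hence the $L^q$ norm of $Pf$ over the stages $k\geq m$ is at most $\big(1+(4q'+1)\delta^{1/q}\big)\|f\|_q$. By \eqref{eq:p3} and \eqref{eq:growth}, the integral of $(Pf)^q$ over the earlier stages is
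\[
\sum_{k<m}(a_k+b_k)\int_{Z_m}(Pf)^q\,d\rho_m\leq\delta\int_{Z_m}(Pf)^q\,d\mu .
\]
This proves (2), and shows that $P$ is well defined on $L^q(\mu)$.

\subsection{The quadratic condition and the pointwise behavior}
Fix $m\geq2$. For $I\in\mathcal{D}_{K_m}$, let $f_I$ be the indicator of $I_+\times Z_{m+1}\subset Y_m$. The center $c(I)$ is an admissible value of $s$, and $P_{m,c(I)}$ has index at least $2$ in the list. By \eqref{eq:p2}, $P_{m,c(I)}f_I=1$ on $\{I\}\times Z_{m+1}$. As in Proposition \ref{prop:pair}(2),
\[
\Big\|\Big(\sum_I|P_{m,c(I)}f_I|^2\Big)^{\frac12}\Big\|_q\geq a_m^{\frac1q},\qquad\Big\|\Big(\sum_I|f_I|^2\Big)^{\frac12}\Big\|_q\leq b_m^{\frac1q}K_m^{\frac12}.
\]
The ratio is at least $\delta^{1/q}K_m^{1/q-1/2}$, which tends to infinity when $q<2$. This proves (3).

Finally, let $x\in X$, let $m$ be any stage later than that of $x$, and write $x^{(m)}=(I,z)$. Since $x^{(m)}\in V_{m,0}\setminus Y$, we have $P_{m,0}\one_Y(x)=0$. By \eqref{eq:p2} and \eqref{eq:p3}, $P_{m,c(I)}\one_Y(x)=1$. This proves (4), and with it Proposition \ref{prop:proj}.

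\section{Proof of Theorem \ref{thm:positive}: a positive semigroup}\label{sec:positive}

By duality we may assume $1<p<2$. Choose $\delta$ with $M_p(\delta)\leq1+\varepsilon$, and let $P_i$ be as in Proposition \ref{prop:proj}. Define
\[
\lambda_i\equiv2^{-i(i+1)},\qquad t_i\equiv2^{i^2},\qquad A\equiv\sum_{i\geq0}\lambda_i(P_i-P_{i+1}).
\]
The series converges in norm on every $L^q(\mu)$, $1<q<\infty$, and on the bounded measurable functions. The operators $P_i-P_{i+1}$ are projections whose pairwise products vanish. Therefore, summing by parts,
\begin{equation}\label{eq:T}
T(z)\equiv e^{-zA}=I+\sum_{i\geq0}(e^{-z\lambda_i}-1)(P_i-P_{i+1})=\sum_{i\geq0}c_i(z)P_i
\end{equation}
for $\Re z>0$, where
\[
c_i(z)\equiv\int_{\lambda_i}^{\lambda_{i-1}}ze^{-z\lambda}\,d\lambda,\qquad\lambda_{-1}\equiv\infty .
\]
We have $\sum_i|c_i(z)|\leq|z|/\Re z$. This gives the asserted norm bound, and hence full angle. For $t>0$ the numbers $c_i(t)$ are nonnegative with sum $1$, so $T(t)$ is a Markov kernel and in particular positive.

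For $i\geq1$ we have $t_i\lambda_i=2^{-i}$ and $t_i\lambda_{i-1}=2^i$, so
\[
c_i(t_i)=e^{-2^{-i}}-e^{-2^i}\geq1-2^{1-i}.
\]
Thus $|P_if|\leq P_i|f|\leq2T(t_i)|f|$ for $i\geq2$. Proposition \ref{prop:proj}(3) now gives
\[
2\,\Nq_p(\{T(t):t>0\})\geq\Nq_p(\{P_i:i\geq2\})=\infty .
\]
By Theorem \ref{thm:char}, $A$ does not have maximal regularity. \qed

\section{Proof of Theorem \ref{thm:contractive}: a contraction semigroup}\label{sec:contractive}

By duality we may assume $p>2$.

\subsection{Moving $L^2$ mass at almost no cost}
In this subsection functions are real and defined on $(0,1)$. Let
\[
\Psi(x)\equiv|1+x|^p-1-px,\qquad c\equiv\tfrac12p(p-1),
\]
so that
\begin{equation}\label{eq:psi0}
\|1+v\|_p^p=1+\int\Psi(v)\qquad\text{whenever }\int v=0 .
\end{equation}
The function $\Psi$ is positive away from $0$. It is asymptotic to $cx^2$ at $0$ and to $|x|^p$ at infinity. Since $p>2$, there is $c_0>0$, and for each $\eta\in(0,1)$ there are $\tau,C_\eta>0$, such that
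\begin{equation}\label{eq:psi}
c_0|x|^p\leq\Psi(x)\leq(1+\eta)cx^2+C_\eta|x|^p\quad(x\in\mathbb{R}),\qquad\Psi(x)\geq(1-\eta)cx^2\quad(|x|\leq\tau).
\end{equation}

\begin{lemma}\label{lem:step}
For each $\kappa\in(0,1)$ there is $\gamma=\gamma(\kappa)>0$ with the following property. Let $g,h$ be bounded functions with $\|g\|_2=\|h\|_2=1$,
\begin{equation}\label{eq:hyp}
|\{|h|>s\}|\leq(\gamma/s)^2\ \text{ for all } s>0,\qquad\text{and}\qquad\|h\|_{p'}\|g\|_p\leq\gamma .
\end{equation}
Then for every $v\in L^p$,
\[
\int\Psi\big(\kappa\langle v,h\rangle g\big)\leq\int_{\{h\neq0\}}\Psi(v).
\]
\end{lemma}

\begin{proof}
Fix $\eta$ with $\kappa^2(1+\eta)/(1-\eta)<1$, and take $\tau$ and $C_\eta$ from \eqref{eq:psi}. Below, $C$ depends only on $p$ and $\eta$. We may assume that $v$ vanishes where $h$ does. Put
\[
D\equiv\int\Psi(v),\qquad b\equiv\langle v,h\rangle,\qquad G\equiv\{|v|>\tau\}.
\]
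By \eqref{eq:psi},
\[
\|v\|_p^p\leq\frac D{c_0},\qquad|G|\leq\frac D{c_0\tau^p},\qquad\|v\one_{G^c}\|_2^2\leq\frac D{(1-\eta)c}.
\]
The decreasing rearrangement of $h$ is at most $\gamma x^{-1/2}$, and $p'<2$. Hence $\|h\one_G\|_{p'}\leq C\gamma|G|^{1/p'-1/2}$, and
\[
\int_G|vh|\leq C\gamma\,D^{\frac1p}D^{\frac1{p'}-\frac12}=C\gamma D^{\frac12}.
\]
Using Cauchy--Schwarz on $G^c$, we obtain
\[
c^{\frac12}|b|\leq\big((1-\eta)^{-\frac12}+C\gamma\big)D^{\frac12}.
\]
We also have $|b|^p\|g\|_p^p\leq\|v\|_p^p\|h\|_{p'}^p\|g\|_p^p\leq\gamma^pD/c_0$. The upper bound in \eqref{eq:psi} now gives
\[
\int\Psi(\kappa bg)\leq\Big[\kappa^2(1+\eta)\big((1-\eta)^{-\frac12}+C\gamma\big)^2+\frac{C_\eta\gamma^p}{c_0}\Big]D .
\]
The bracket is less than $1$ when $\gamma$ is small.
\end{proof}

\subsection{A contraction with a spectral gap on $L^p$ but none on $L^2$}
Let $Ef\equiv\int_0^1f$, regarded as a constant function.

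\begin{proposition}\label{prop:S}
There is an operator $N$, bounded on both $L^p(0,1)$ and $L^2(0,1)$, with $EN=NE=0$, such that
\begin{enumerate}
\item $\|N^n\|_{L^p\to L^p}\leq2^{-n^2}$ for all $n\geq1$;
\item $S\equiv E+N$ is a contraction on $L^p$, and $S1=1$;
\item every complex $w$ with $|w|<1$ is an eigenvalue of $S$ on $L^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\gamma,d>0$, consider the function $\gamma x^{-1/2}$ restricted to $(de^{-1/\gamma^2},d)$. It is bounded, has $L^2$ norm $1$, and satisfies the first condition in \eqref{eq:hyp}. By H\"older's inequality its $L^{p'}$ norm is at most $d^{1/p'-1/2}$, which tends to $0$ with $d$. Changing its sign on a suitable initial interval makes its integral zero.

Let $\kappa_i\equiv1-1/i$ for $i\geq2$. Translating functions of this kind, we choose inductively real bounded $h_1,h_2,\dots$, with $h_i$ supported in $(2^{-i},2^{1-i})$, $\int h_i=0$ and $\|h_i\|_2=1$. For $i\geq2$ we use $\gamma=\gamma(\kappa_i)$, and take $d$ so small that
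\begin{equation}\label{eq:sep}
\|h_i\|_{p'}\max_{j<i}\|h_j\|_p\leq\min\big(\gamma(\kappa_i),2^{-i^2}\big).
\end{equation}
Define
\[
Nf\equiv\sum_{i\geq2}\kappa_i\langle f,h_i\rangle h_{i-1}.
\]
The $h_i$ are orthonormal and have mean zero, so $N$ is a contraction on $L^2$ and $EN=NE=0$. Their supports are disjoint, so by \eqref{eq:sep},
\[
\|N^nf\|_p^p\leq\sum_{i>n}\|h_i\|_{p'}^p\|h_{i-n}\|_p^p\int_{\{h_i\neq0\}}|f|^p\leq2^{-n^2p}\|f\|_p^p .
\]
This is (1).

For (2), let $f=1+v$ be real with $\int v=0$. Then $Sf=1+Nv$ and $\int Nv=0$. By \eqref{eq:psi0}, disjointness of supports and Lemma \ref{lem:step},
\[
\|Sf\|_p^p=1+\sum_{i\geq2}\int\Psi\big(\kappa_i\langle v,h_i\rangle h_{i-1}\big)\leq1+\int\Psi(v)=\|f\|_p^p .
\]
By homogeneity this covers every real $f$ with $\int f\neq0$, and by density every real $f$. For complex $f$, apply the real case to $\Re(e^{i\alpha}f)$ and integrate over $\alpha\in(0,2\pi)$.

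For (3), the function $\phi_w\equiv\sum_{i\geq1}iw^{i-1}h_i$ lies in $L^2$, and $S\phi_w=N\phi_w=w\phi_w$.
\end{proof}

Let $U(\zeta)\equiv e^{-\zeta(I-S)}$. On $L^p$ we have $\|U(\zeta)\|\leq e^{2|\zeta|}$, and $\|U(t)\|\leq e^{-t}e^{t\|S\|}\leq1$ for $t>0$. Since $EN=NE=0$,
\[
U(\zeta)=E+e^{-\zeta}\Big(I-E+\sum_{n\geq1}\frac{\zeta^nN^n}{n!}\Big).
\]
By Proposition \ref{prop:S}(1), the last sum has norm at most $C_\beta e^{\beta|\zeta|}$ for every $\beta>0$. Given $\theta<\pi/2$, take $\beta=\frac12\cos\theta$ to obtain
\begin{equation}\label{eq:U}
\log\|U(\zeta)\|_{L^p\to L^p}\leq\min\big(2|\zeta|,\,C_\theta e^{-\beta|\zeta|}\big),\qquad\zeta\in\Sigma_\theta .
\end{equation}

\subsection{Independent copies at separated rates}
Let $\mu$ be the product measure on $(0,1)^{\mathbb{N}}$. Let $S_k$ and $U_k(\zeta)$ denote $S$ and $U(\zeta)$ acting in the $k$th variable. By Fubini's theorem this does not change their $L^p$ norms, and operators acting in different variables commute. Define
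\[
A\equiv\sum_{k\geq1}2^{-k}(I-S_k),\qquad\text{so that}\qquad T(z)=e^{-zA}=\prod_{k\geq1}U_k(2^{-k}z).
\]
Then $\|T(t)\|\leq1$ for $t>0$. By \eqref{eq:U}, for $z\in\Sigma_\theta$,
\[
\log\|T(z)\|\leq\sum_{k\in\mathbb{Z}}\min\big(2^{1-k}|z|,\,C_\theta e^{-\beta2^{-k}|z|}\big),
\]
and the right side is bounded independently of $z$. So $T$ has full angle.

Suppose now that $\omega_R(A)<\pi/2$. By Theorem \ref{thm:char} there is $\theta\in(0,\pi/2)$ with
\[
C\equiv\Nq_p(\{T(z):z\in\Sigma_\theta\})<\infty .
\]
Fix $\zeta\in\Sigma_\theta$ and $\phi\in L^p(0,1)$, and put $f_k(x)\equiv\phi(x_k)$. Since $U$ fixes constants, only the $k$th factor of $T$ acts on $f_k$, and
\[
T(2^k\zeta)f_k(x)=(U(\zeta)\phi)(x_k).
\]
Hence \eqref{eq:quad} gives, for every $K$,
\[
\Big\|\frac1K\sum_{k=1}^K|(U(\zeta)\phi)(x_k)|^2\Big\|_{\frac p2}\leq C^2\Big\|\frac1K\sum_{k=1}^K|\phi(x_k)|^2\Big\|_{\frac p2}.
\]
Letting $K\to\infty$, the law of large numbers in $L^{p/2}$ yields
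\begin{equation}\label{eq:L2}
\|U(\zeta)\phi\|_2\leq C\|\phi\|_2,\qquad\zeta\in\Sigma_\theta .
\end{equation}
Since $U(\zeta)$ is bounded on $L^2$, this extends by density to all $\phi\in L^2$.

Choose $0<\alpha<\theta$ and $\cos\alpha<r<1$. Apply \eqref{eq:L2} with $\zeta=te^{i\alpha}$ to an eigenfunction of $S$ with eigenvalue $w=re^{-i\alpha}$. We obtain
\[
e^{t(r-\cos\alpha)}=\big|e^{-\zeta(1-w)}\big|\leq C\qquad\text{for all } t>0,
\]
which is impossible. Therefore $\omega_R(A)\geq\pi/2$, and $A$ does not have maximal regularity. Theorem \ref{thm:sector}(1) gives $\omega_R(A)=\pi/2$. \qed

\appendix

\section{The pointwise ergodic theorem fails for positive power bounded operators}\label{app}

Akcoglu \cite{Ak} proved that if $W$ is a positive contraction on $L^p$, $1<p<\infty$, then the averages
\[
M_nf\equiv\frac1n\sum_{k=1}^nW^kf
\]
converge almost everywhere, and $\sup_n|M_nf|$ is controlled by $f$ in $L^p$. Mart\'in-Reyes and de la Torre \cite{MRdT} used weighted inequalities to replace contractivity by mean boundedness when $W$ has a positive inverse. Without positivity, almost everywhere convergence can fail for power bounded operators \cite{Fe}. The maximal inequality for all positive mean bounded operators is asserted in \cite{Br}. The example below shows that it does not hold in that generality.

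\begin{theorem}\label{thm:ergodic}
Let $1<p<\infty$ and $\varepsilon>0$. There are a space $(X,\mu)$ of infinite measure, a set $Y$ of measure $1$, and a Markov kernel $W$ that is power bounded on $L^q(\mu)$ for every $1<q<\infty$, such that
\[
\sup_n\|W^n\|_{L^p\to L^p}\leq1+\varepsilon,
\]
and yet for every $x\in X$,
\[
\liminf_{n\to\infty}M_n\one_Y(x)=0,\qquad\limsup_{n\to\infty}M_n\one_Y(x)=1 .
\]
In particular $\sup_nM_n\one_Y$ does not belong to weak $L^q$ for any $q<\infty$.
\end{theorem}

\begin{proof}
Choose $\delta$ with $M_p(\delta)\leq1+\varepsilon$, and let $W\equiv T(1)$, with $T$ as in \eqref{eq:T}. That formula did not use the restriction $p<2$. Each $W^k=T(k)$ is a convex combination of the $P_i$, so the norm bounds follow from Proposition \ref{prop:proj}(2).

The average $M_n$ is also a convex combination of the $P_i$. For $n=t_i$ and $i\geq1$, the coefficient of $P_i$ is
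\[
\frac1{t_i}\sum_{k=1}^{t_i}\big(e^{-k\lambda_i}-e^{-k\lambda_{i-1}}\big)\geq e^{-t_i\lambda_i}-\frac1{t_i\lambda_{i-1}}\geq1-2^{1-i}.
\]
Since $0\leq P_j\one_Y\leq1$ for all $j$, it follows that $|M_{t_i}\one_Y-P_i\one_Y|\leq2^{1-i}$ everywhere. Proposition \ref{prop:proj}(4) gives the two limits. Finally, $\sup_nM_n\one_Y=1$ on all of $X$, which has infinite measure.
\end{proof}

\end{document}
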